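\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[marginratio=1:1,tmargin=117pt,height=600pt]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\R{\mathbb{R}}
\newcommand\D{\mathbb{D}}
\newcommand\cD{\overline{D}}
\newcommand\Ca{\mathcal{C}}
\newcommand\Ma{\mathcal{M}}
\newcommand\eps{\varepsilon}
\newcommand\defeq{:=}
\newcommand\dimH{\dim_{\mathrm{H}}}
\newcommand\dimhyp{\dim_{\mathrm{hyp}}}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Removability of the non-escaping set]{On the removability of the non-escaping set in the plane and the punctured plane}
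\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterise the transcendental entire functions whose hyperbolic dimension is greater than one. They are exactly those for which the complement of the escaping set $I(f)$ has positive analytic capacity, that is, is not removable for bounded holomorphic functions. Nothing is assumed about the growth or the singular values of $f$. In particular, if the set of non-escaping points contains a continuum, or has Hausdorff dimension greater than one, then it contains a hyperbolic set of dimension greater than one.

This links the connectivity of the escaping set to the dimension of the Julia set. If $J(f)$ has dimension one, then $I(f)$ is a spider's web that contains the Fatou set, and all periodic points are repelling. Finally, we show that in the punctured plane only one alternative occurs: every transcendental self-map of $\C^*$ has hyperbolic dimension greater than one.
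\end{abstract}
\maketitle

\section{Introduction}

In this paper $S$ is either the plane $\C$ or the punctured plane $\C^*\defeq\C\setminus\{0\}$, and $f$ is a \emph{transcendental self-map of $S$}, by which we mean a holomorphic map $f:S\to S$ with an essential singularity at each point of $\widehat\C\setminus S$. For $S=\C$ these are the transcendental entire functions. The \emph{Fatou set} $F(f)$ is the largest open subset of $S$ on which the iterates $f^n$ form a normal family, the \emph{Julia set} is $J(f)\defeq S\setminus F(f)$, and the \emph{escaping set} is
\[
I(f)\defeq\{z\in S : (f^n(z))_{n\in\N}\text{ has no accumulation point in }S\}.
\]
The surveys \cite{Ber93,BR25} give an introduction to these sets.

Much of the work on $I(f)$ concerns its connectivity. Eremenko \cite{Ere89} conjectured that the escaping set of a transcendental entire function has no bounded components. This is false in general \cite{MRW25}, but it is true whenever $I(f)$ is connected. Rippon and Stallard \cite{RS11} proved that a disconnected escaping set has infinitely many components, and Evdoridou, Mart\'i-Pete and Sixsmith \cite{EMS19} developed the corresponding theory in $\C^*$. For many entire functions $I(f)$ is a \emph{spider's web} \cite{RS12}: it is connected, and it contains the boundaries of an increasing sequence of bounded simply connected domains that exhaust $\C$. These properties depend on how thin the \emph{non-escaping set} $S\setminus I(f)$ is. For instance, each of the disconnected escaping sets in \cite[Section~4]{EMS19} is separated by curves of non-escaping points.

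The non-escaping set is also central to the dimension theory of Julia sets. A compact set $\Lambda\subseteq S$ is \emph{hyperbolic} if $f(\Lambda)\subseteq\Lambda$ and $|(f^k)'|>1$ on $\Lambda$ for some $k\in\N$. Such sets lie in $J(f)\setminus I(f)$. The \emph{hyperbolic dimension} $\dimhyp f$ is the supremum of their Hausdorff dimensions, so $\dimhyp f\leq\dimH J(f)$.

Suppose that $f$ is entire. Baker \cite{Bak75} showed that $J(f)$ contains a continuum, and hence $\dimH J(f)\geq1$. Bishop \cite{Bis18} constructed a function for which equality holds (see also \cite{BL21}), and Bergweiler \cite{Ber12} showed that $\dimhyp f$ can be arbitrarily small. On the other hand, Stallard \cite{Sta96} proved that $\dimH J(f)>1$ if the set of singular values of $f$ is bounded. Bara\'nski, Karpi\'nska and Zdunik \cite{BKZ09} strengthened this by showing that $\dimhyp f>1$ whenever $f$ has a logarithmic tract, and Waterman \cite{Wat19} extended their method to certain direct tracts, under a restriction on the singular values. More recently, Bara\'nski, Karpi\'nska, Mart\'i-Pete, Pardo-Sim\'on and Zdunik \cite[Theorem~C]{BKMPZ25} found hyperbolic sets of dimension greater than one in the boundary of every bounded immediate attracting basin.

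Each of these results gives a sufficient condition, and in each case the hypothesis provides some control of the singular values. Our main theorem gives a necessary and sufficient condition, valid for all transcendental entire functions. We denote analytic capacity by $\gamma$ (see Section~\ref{sec:capacity}). Thus $\gamma(E)=0$ if and only if every compact subset of $E$ is removable for bounded holomorphic functions.

\begin{theorem}\label{thm:main}
Let $f$ be a transcendental entire function. The following are equivalent:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\dimhyp f>1$;
\item $\C\setminus I(f)$ has Hausdorff dimension greater than one;
\item $\C\setminus I(f)$ has positive analytic capacity;
\item there is an open disc $D$ such that
\[
\lim_{N\to\infty}\gamma\bigl(\{z\in D : f^n(z)\in D\text{ for some }n\geq N\}\bigr)>0.
\]
\end{enumerate}
\end{theorem}

\begin{remarks}\mbox{}
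\begin{enumerate}[label=(\roman*)]
\item It is easy to see that each condition implies the next, and the work lies in going back. Rempe \cite{Rem09} showed that $\dimhyp f$ is the dimension of the radial Julia set, which consists of the points of $J(f)$ at which a disc of fixed size can be pulled back univalently infinitely often. Non-escaping points need not have this property, and so already the implication from (b) to (a) needs a different method.
\item The bound in (a) cannot be improved, even if $\C\setminus I(f)$ has interior. Indeed, the hyperbolic dimension of $\lambda e^z$ tends to $1$ as $\lambda\to0$ \cite[Theorem~7.2]{UZ03}.
\item The map $z\mapsto z^2$ satisfies (b), (c) and (d), but not (a). However, transcendence is only used in Lemma~\ref{lem:not-flat}, and by \cite{EvS11} that lemma holds for every polynomial of degree at least two whose Julia set does not lie in a circle or a line. So Theorem~\ref{thm:main} is also true for these polynomials. For polynomial Julia sets that contain a continuum, this kind of lower bound goes back to Zdunik \cite{Zdu90} and to Przytycki and Zdunik \cite{PZ21}.
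\end{enumerate}
\end{remarks}

When the conditions of Theorem~\ref{thm:main} fail, the escaping set is connected in a very strong sense.

\begin{theorem}\label{thm:connectivity}
Let $f$ be a transcendental entire function such that $\dimhyp f\leq1$; for example, suppose that $\dimH J(f)=1$. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item for each $\eta>0$ there is an open set $O\subseteq\C$ with $\gamma(O)\leq\eta$ such that $f^n\to\infty$ uniformly on bounded subsets of $\C\setminus O$;
\item every non-escaping point lies in arbitrarily small domains whose boundaries are contained in $I(f)$;
\item $I(f)\cap V$ is connected for every domain $V\subseteq\C$, and $I(f)$ is a spider's web.
\end{enumerate}
\end{theorem}

In particular, Eremenko's conjecture is true for every entire function whose Julia set has dimension one. Next we list some conditions under which Theorem~\ref{thm:main} applies.

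\begin{corollary}\label{cor:list}
Let $f$ be a transcendental entire function. Then $\dimhyp f>1$, and hence $\dimH J(f)>1$, in each of the following cases:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $I(f)$ is disconnected or, more generally, is not a spider's web;
\item some Fatou component, periodic or not, is not contained in $I(f)$;
\item $f$ has a periodic point that is not repelling;
\item $\C\setminus I(f)$ contains a continuum, or has positive area, or meets a rectifiable curve in a set of positive length;
\item $f$ is bounded on some unbounded connected set.
\end{enumerate}
\end{corollary}

Case (v) shows how the theorems of \cite{Sta96,BKZ09,Wat19} follow, for entire functions, from Theorem~\ref{thm:main}. Note that case (ii) concerns the whole Julia set. We make no claim about the boundary of an individual Fatou component, which is the subject of \cite{BKMPZ25}.

Finally, we turn to the punctured plane. Here the non-escaping set is never removable, and there is no analogue of the examples of Bishop and Bergweiler.

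\begin{theorem}\label{thm:punctured}
Let $f$ be a transcendental self-map of $\C^*$. Then $\dimhyp f>1$. In particular, $\dimH(J(f)\setminus I(f))>1$.
\end{theorem}

The idea of the proofs is to pull back bounded holomorphic functions instead of discs, since this can be done regardless of critical points. We show that whenever an orbit in the Julia set visits a disc $D$, there is a small scale around its starting point at which the preimage of \emph{every} subset of $D$ of definite capacity has definite relative capacity. If there are many disjoint recurrent sets of definite capacity, then these local pieces can be reassembled without loss, and this gives an invariant set of positive pressure at the exponent one. If there are not, then we show that a recurrent set of positive capacity would give rise to a subset of a smooth arc, of positive length, consisting of points with dense orbits. A rescaling argument rules this out. The alternative between smoothness and dimension greater than one is familiar from \cite{Zdu90} and from the work of Bishop and Jones \cite{BJ97} on Kleinian groups. Our main tools are the theorems of Tolsa and of David on analytic capacity.\\

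\noindent
\textbf{Structure.} Section~\ref{sec:capacity} contains the results on analytic capacity, and involves no dynamics. In Section~\ref{sec:criterion} we obtain a criterion for $\dimhyp f>1$, and in Section~\ref{sec:recurrent} we use it to prove Theorem~\ref{thm:key}, from which the other results follow. Theorems~\ref{thm:main} and~\ref{thm:connectivity} and Corollary~\ref{cor:list} are deduced in Section~\ref{sec:plane}, and Theorem~\ref{thm:punctured} in Section~\ref{sec:punctured}.\\

\noindent
\textbf{Notation.} We write $D(z,r)$ and $\cD(z,r)$ for the open and closed discs with centre $z$ and radius $r$, and $\D\defeq D(0,1)$. If $B=\cD(z,r)$, then $kB\defeq\cD(z,kr)$. Neighbourhoods are open, and continua have more than one point. \emph{Length} means one-dimensional Hausdorff measure, and \emph{capacity} means analytic capacity. A \emph{smooth arc} is the image of $[0,1]$ under an injective $C^1$ map with non-vanishing derivative.

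\section{Analytic capacity of unions and preimages}\label{sec:capacity}

The \emph{analytic capacity} of a compact set $E\subseteq\C$ is
\[
\gamma(E)\defeq\max|F'(\infty)|,\quad\text{where }F'(\infty)\defeq\lim_{z\to\infty}zF(z),
\]
and the maximum is taken over all holomorphic functions $F$ on $\widehat\C\setminus E$ with $|F|\leq1$ and $F(\infty)=0$. The capacity of an arbitrary set is the supremum of the capacities of its compact subsets. We start with some classical properties.

\begin{lemma}\label{lem:classical}\mbox{}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Capacity is monotone, and $\gamma(\lambda E+w)=|\lambda|\gamma(E)$. A finite union of discs has capacity at most the sum of their radii.
\item If $E$ is a continuum, then $\gamma(E)\geq\frac14\diam E$. If $E$ is a Borel set with $\dimH E>1$, then $\gamma(E)>0$.
\item The capacity of a compact set is the infimum of the capacities of its neighbourhoods.
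\item If $\phi$ is holomorphic near $\cD(z,2r)$ and $|\phi'/\lambda-1|\leq1/2$ on this disc, where $\lambda\neq0$, then $\gamma(\phi(E))\geq|\lambda|\gamma(E)/20$ for all compact sets $E\subseteq\cD(z,r)$.
\end{enumerate}
\end{lemma}

For (i)--(iii), see \cite[Chapter~1]{Tol14}. For (iv), let $F$ be extremal for $E$, and subtract from $(F\circ\phi^{-1})\cdot(\phi^{-1})'$ its Cauchy integral over $\phi(\partial D(z,2r))$. The result extends holomorphically to $\widehat\C\setminus\phi(E)$, is bounded by $20/|\lambda|$, vanishes at $\infty$, and has derivative $F'(\infty)$ there.

For a complex measure $\nu$ of finite total variation $\|\nu\|$, we set
\[
\Ca\nu(z)\defeq\int\frac{d\nu(\zeta)}{\zeta-z},\qquad
\Ca_*\nu(z)\defeq\sup_{r>0}\biggl|\int_{|\zeta-z|>r}\frac{d\nu(\zeta)}{\zeta-z}\biggr|,
\]
and $\Ma\nu(z)\defeq\sup_{r>0}|\nu|(\cD(z,r))/r$. We call a finite positive measure $\sigma$ \emph{dominated} if $\sigma(E)\leq\gamma(E)$ for every Borel set $E$. In this case $\sigma(\cD(z,r))\leq r$ for all $z$ and $r$. The next lemma collects the results of Tolsa \cite{Tol03} that we need.

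\begin{lemma}\label{lem:tolsa}
There is an absolute constant $A\geq1$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For Borel sets $E_1,E_2,\ldots$, we have $\gamma(\bigcup_kE_k)\leq A\sum_k\gamma(E_k)$.
\item For every complex measure $\nu$ and every $\lambda>0$,
\[
\gamma(\{z : \Ca_*\nu(z)+\Ma\nu(z)\geq\lambda\})\leq A\|\nu\|/\lambda.
\]
\item Every compact set $E$ carries a dominated measure of mass at least $\gamma(E)/A$.
\end{enumerate}
\end{lemma}

These follow from the comparability of $\gamma$ with the capacity $\gamma_+$ \cite[Theorem~6.1]{Tol14}. Part (i) is \cite[Corollary~6.3]{Tol14}. For (ii), apply \cite[Proposition~4.16]{Tol14} to $\Ca_*\nu$ and the Vitali covering lemma to $\Ma\nu$. For (iii), recall from \cite[Theorem~4.14]{Tol14} that $\gamma(E)$ is comparable to the supremum of the masses of the measures $\sigma$ on $E$ for which $\sigma(D(z,r))\leq r$ for all discs, and the Cauchy operator on $L^2(\sigma)$ has norm at most one. Both conditions pass to restrictions of $\sigma$, so a fixed multiple of any such measure is dominated.

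We also use the solution of Vitushkin's conjecture, in which one direction is a consequence of Calder\'on's theorem and the other is due to David \cite{Dav98}; see \cite[Chapter~7]{Tol14}. Recall that a rectifiable curve is covered, up to a set of length zero, by countably many smooth arcs.

\begin{lemma}\label{lem:david}
A compact set of finite length has positive capacity if and only if it meets some smooth arc in a set of positive length.
\end{lemma}

The following duality is classical, and goes back to Garabedian and Havin.

\begin{lemma}\label{lem:dual}
Let $W$ be a neighbourhood of a compact set $E$, and let $t>\gamma(E)$. Then there are a bounded neighbourhood $U$ of $E$ with $\overline U\subseteq W$, and a complex measure $\nu$ on $\partial U$, such that $\|\nu\|<t$ and $\Ca\nu=1$ on $U$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:classical}~(iii), we can choose $U$ with $\gamma(\overline U)<t$. If $F$ is rational, with poles in $U$ and $F(\infty)=0$, then $|F'(\infty)|\leq\gamma(\overline U)\max_{\partial U}|F|$. By the Hahn--Banach theorem, there is a measure $\nu$ on $\partial U$ with $\|\nu\|\leq\gamma(\overline U)$ and $\int F\,d\nu=F'(\infty)$ for all such $F$. Now take $F(\zeta)=1/(\zeta-z)$, where $z\in U$.
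\end{proof}

We now prove the two results that drive the paper. The first says that a set can be replaced by small pieces placed near it, at a bounded cost in capacity. It is in the spirit of Vitushkin's instability of capacity and of the almost-additivity theorems in \cite{ERV18}. Set
\[
c_0\defeq\frac1{34A}\quad\text{and}\quad c_1\defeq\frac{c_0}{6A}.
\]

\begin{lemma}\label{lem:union}
Let $Y$ be a compact set, and suppose that each point of $Y$ is the centre of a given closed disc. Then we can select finitely many of these discs, $B_j=\cD(z_j,r_j)$, which are pairwise disjoint and have the following properties for any compact sets $E_j\subseteq B_j$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\sigma$ is dominated and $\gamma(E_j)\geq\sigma(6B_j)$ for all $j$, then $\gamma(\bigcup_jE_j)\geq c_0\sigma(Y)$.
\item If $0<\eps\leq1$ and $\gamma(E_j)\geq\eps r_j$ for all $j$, then $\gamma(\bigcup_jE_j)\geq c_1\eps\gamma(Y)$.
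\end{enumerate}
\end{lemma}
\begin{proof}
By compactness and the Vitali covering lemma, we can select finitely many discs such that the discs $2B_j$ are pairwise disjoint and the discs $6B_j$ cover $Y$. Part (ii) follows by applying (i) to $\eps\sigma/6$, where $\sigma$ is the measure on $Y$ given by Lemma~\ref{lem:tolsa}~(iii).

To prove (i), let $t>\gamma(\bigcup_jE_j)$, let $\nu$ be given by Lemma~\ref{lem:dual} for $\bigcup_jE_j$, and let $\nu_j$ be the restriction of $\nu$ to $2B_j$. Call $j$ \emph{heavy} if $|\Ca\nu_j|\geq1/2$ everywhere on $E_j$. In this case Lemma~\ref{lem:tolsa}~(ii) gives $\sigma(6B_j)\leq\gamma(E_j)\leq2A\|\nu_j\|$. Hence the discs $6B_j$ with $j$ heavy have total $\sigma$-measure at most $2At$.

Suppose that $j$ is not heavy. Since $\Ca\nu=1$ on $E_j$, there is $x\in E_j$ with $|\Ca(\nu-\nu_j)(x)|\geq1/2$. Let $y\in6B_j$, and put $B\defeq\cD(y,14r_j)$, so that $2B_j\subseteq B$. The part of $\nu-\nu_j$ in $B$ lies at distance at least $r_j$ from $x$, and so contributes at most $14\Ma\nu(y)$ to $|\Ca(\nu-\nu_j)(x)|$. Since $|x-y|\leq7r_j$, we also have
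\[
\int_{\C\setminus B}\Bigl|\frac1{\zeta-x}-\frac1{\zeta-y}\Bigr|\,d|\nu|(\zeta)\leq\int_{\C\setminus B}\frac{14r_j}{|\zeta-y|^2}\,d|\nu|(\zeta)\leq2\Ma\nu(y).
\]
Therefore $\Ca_*\nu(y)+16\Ma\nu(y)\geq1/2$. By Lemma~\ref{lem:tolsa}~(ii), the union of the discs $6B_j$ with $j$ not heavy has capacity, and hence $\sigma$-measure, at most $32At$. We conclude that $\sigma(Y)\leq34At$, which proves (i).
\end{proof}

The second result takes the place of Koebe's theorem. It is important that the constants do not depend on the behaviour of $g$ outside the unit disc.

\begin{proposition}\label{prop:preimage}
For each $a\in(0,1]$ there are constants $L=L(a)>1$, $\rho=\rho(a)>1$ and $\eps=\eps(a)\in(0,1)$ with the following property. Suppose that $g$ is holomorphic near $\cD(0,\rho)$, with
\[
|g(0)|<1\quad\text{and}\quad\max_{|z|\leq1}|g(z)|=L.
\]
Then $\gamma(\cD(0,\rho)\cap g^{-1}(X))\geq\eps\rho$ for every compact set $X\subseteq\D$ with $\gamma(X)\geq a$.
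\end{proposition}
\begin{proof}
Set $L\defeq12/a^2$, $\rho\defeq400L$ and $E\defeq\cD(0,\rho)\cap g^{-1}(X)$. Let $F$ be extremal for $X$. For $|w|>1$ we have $F(w)=\sum_{k\geq1}b_kw^{-k}$, with $|b_1|\geq a$ and $|b_k|\leq1$. Hence
\[
|F(w)|\geq\frac1{|w|}\Bigl(a-\frac1{|w|-1}\Bigr)\geq\frac2L\quad\text{for }|w|=\frac4a.
\]
On the other hand, $|F(w)|\leq1/L$ for $|w|\geq L$, by Schwarz's lemma.

By the maximum principle, there is a continuum $Q\subseteq\cD(0,2)$ joining the circles $|z|=1$ and $|z|=2$ on which $|g|\geq L$. By Schwarz's lemma, $|g|<4$ on $\cD(0,1/L)$. So the set
\[
P\defeq\{z\in\cD(0,2) : |g(z)|=4/a\}
\]
separates $\cD(0,1/L)$ from $Q$ in $\cD(0,2)$. Since a closed disc is unicoherent, some component of $P$ also separates these sets. This component has diameter at least $1/L$. Indeed, otherwise it lies in a closed disc of radius less than $1/L$, and the complement of that disc in $\cD(0,2)$ is connected and meets both sets. Thus $P$ and $Q$ both have capacity at least $1/(4L)$. They are disjoint from $E$, and the function $G\defeq F\circ g$ satisfies
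\begin{equation}\label{eq:gap}
|G(p)-G(q)|\geq1/L,\quad\text{for }p\in P\text{ and }q\in Q.
\end{equation}

We show that if $\gamma(E)$ is small, then $G$ is close to a holomorphic function, and that this is incompatible with \eqref{eq:gap}. Suppose that $\gamma(E)<t\leq1$, and take $U$ and $\nu$ from Lemma~\ref{lem:dual}, with $\overline U$ disjoint from $P\cup Q$. Let $\nu'$ be the restriction of $G\nu$ to $D(0,\rho)$, so that $\|\nu'\|<t$. On $D(0,\rho)$, define
\[
H\defeq G\cdot(1-\Ca\nu)+\Ca\nu',
\]
where the first term is understood to vanish on all of $U$. Then $H$ is holomorphic on $U\cap D(0,\rho)$. On $D(0,\rho)\setminus E$, the function $G$ is holomorphic, and so $\bar\partial H=\pi G\nu-\pi\nu'=0$ in the sense of distributions. By Weyl's lemma, after a modification on a subset of $\partial U$ of zero area, $H$ is holomorphic on $D(0,\rho)$.

The integrals of $|\Ca\nu|$ and $|\Ca\nu'|$ over $D(0,\rho)$ are each at most $2\pi\rho t$. Hence the mean value of $|H|$ on this disc is at most $2$, and so $|H|\leq8$ on $D(0,\rho/2)$. By Schwarz's lemma, any two values of $H$ on $\cD(0,2)$ differ by at most $128/\rho<1/(3L)$. It follows from \eqref{eq:gap} that
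\[
|\Ca\nu|+|\Ca\nu'|\geq|G-H|\geq\frac1{3L}
\]
either on all of $P$, or on all of $Q$. By Lemma~\ref{lem:tolsa}~(i) and (ii), we obtain $1/(4L)\leq12A^2Lt$. Therefore $\gamma(E)\geq1/(48A^2L^2)$, and we can take $\eps\defeq1/(48A^2L^2\rho)$.
\end{proof}

\section{A criterion for hyperbolic dimension greater than one}\label{sec:criterion}

In this section and the next, $f$ is a transcendental self-map of $S$, and $J\defeq J(f)$. All neighbourhoods are taken in $S$. We use the following standard facts; see \cite{Ber93} for $S=\C$, and \cite{Rad53,Bha69} for $S=\C^*$. The last of them is the blowing-up property.

\begin{lemma}\label{lem:julia}
The set $J$ is perfect, unbounded and completely invariant, and the repelling periodic points are dense in $J$. If an open set $V\subseteq S$ meets $J$, then every $w\in S$, with at most one exception, lies in $f^n(V)$ for all sufficiently large $n$. In particular, $\sup_V|f^n|\to\infty$ as $n\to\infty$.
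\end{lemma}

We first apply Proposition~\ref{prop:preimage} to the iterates of $f$.

\begin{lemma}\label{lem:disc}
Let $D=D(w,s)$ be a disc, let $a\in(0,1]$, and let $L$, $\rho$ and $\eps$ be as in Proposition~\ref{prop:preimage}. For every compact set $Z\subseteq J$ and every $\eta>0$, there are a neighbourhood $W$ of $Z$ and $N\in\N$ with the following property. If $z\in W$, $n\geq N$ and $f^n(z)\in D$, then there is a unique $d\in(0,\eta/\rho)$ such that
\begin{equation}\label{eq:d}
\max_{\cD(z,d)}|f^n-w|=Ls.
\end{equation}
The disc $B\defeq\cD(z,\rho d)$ lies in $S$, and
\begin{equation}\label{eq:disc}
\gamma(B\cap f^{-n}(X))\geq\eps\rho d,\quad\text{for all compact }X\subseteq D\text{ with }\gamma(X)\geq as.
\end{equation}
\end{lemma}
\begin{proof}
We can assume that the $2\eta$-neighbourhood of $Z$ in $\C$ lies in $S$. Cover $Z$ by finitely many open discs of radius $\eta/(2\rho)$ with centres in $Z$, and let $W$ be their union. By Lemma~\ref{lem:julia}, for all large $n$ each of these discs contains a point where $|f^n-w|>Ls$. This gives the existence of $d$, and uniqueness follows from the maximum principle. Now apply Proposition~\ref{prop:preimage} to $g(\zeta)\defeq(f^n(z+d\zeta)-w)/s$.
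\end{proof}

For an open disc $D\subseteq\C$ and $N\in\N$, put $R_N(D)\defeq\bigcup_{n\geq N}f^{-n}(D)$. We define the \emph{recurrent capacity} of a compact set $Z\subseteq J$ by
\[
\kappa_D(Z)\defeq\inf\{\gamma(W\cap R_N(D)) : W\text{ is a neighbourhood of }Z,\ N\in\N\}.
\]
This quantity increases with $D$ and with $Z$. By Lemma~\ref{lem:classical}~(iii), we have $\kappa_D(Z)\leq\gamma(Z)$, with equality if the orbit of each point of $Z$ visits $D$ infinitely often.

A \emph{return map} is a map $T$, defined on a finite union of pairwise disjoint closed discs $B_j\subseteq S$, such that $T=f^{n_j}$ on $B_j$ for some $n_j\geq1$. We call the numbers $n_j$ the \emph{times} of $T$. We say that $T$ has \emph{type} $(D,\alpha,\beta)$ if
\[
\gamma(T^{-1}(X))\geq\beta,\quad\text{for all compact }X\subseteq D\text{ with }\gamma(X)\geq\alpha.
\]
Such a map also transports recurrent capacity.

\begin{lemma}\label{lem:transport}
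If $T$ is a return map of type $(D,\alpha,\beta)$, and $X\subseteq D\cap J$ is a compact set with $\kappa_D(X)>\alpha$, then $\kappa_D(T^{-1}(X))\geq\beta$.
\end{lemma}
\begin{proof}
Let $W$ be a neighbourhood of $T^{-1}(X)$, and let $N\in\N$. Since the domain of $T$ is compact, $X$ has a neighbourhood $W'\subseteq D$ with $T^{-1}(W')\subseteq W$. Choose a compact set $X'\subseteq W'\cap R_N(D)$ with $\gamma(X')\geq\alpha$. Then $T^{-1}(X')$ lies in $W\cap R_N(D)$, and has capacity at least $\beta$.
\end{proof}

\begin{lemma}\label{lem:return}
Let $D=D(w,s)$ and $a\in(0,1]$. Suppose that $Z_1,\ldots,Z_M$ are pairwise disjoint compact subsets of $J$ with $\kappa_D(Z_i)>\beta>0$. Then, for every neighbourhood $V$ of their union and every $N_0\in\N$, there is a return map of type
\[
\bigl(D,\ as,\ c_1\beta\min\{1,M\eps(a)\}\bigr)
\]
whose domain lies in $V$ and whose times are at least $N_0$.
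\end{lemma}
\begin{proof}
Choose $\eta>0$ so that the $7\eta$-neighbourhoods of the sets $Z_i$ are pairwise disjoint and lie in $V$. Take $W$ and $N\geq N_0$ from Lemma~\ref{lem:disc}, applied to $\bigcup_iZ_i$. For each $i$, there is a compact set $Y_i\subseteq W\cap R_N(D)$, lying in the $\eta$-neighbourhood of $Z_i$, with $\gamma(Y_i)>\beta$. Let $\sigma_i$ be a dominated measure on $Y_i$ of mass at least $\beta/A$, and set
\[
Y\defeq\bigcup_iY_i\quad\text{and}\quad\sigma\defeq\min\Bigl\{\frac1M,\frac\eps6\Bigr\}\sum_i\sigma_i,
\]
where $\eps=\eps(a)$. Then $\sigma$ is dominated, and $c_0\sigma(Y)\geq c_1\beta\min\{1,M\eps\}$.

Each point of $Y$ is the centre of a disc $B\subseteq V$, of radius $r=\rho d<\eta$, that satisfies \eqref{eq:disc} for some $n\geq N$. The disc $6B$ meets only one of the sets $Y_i$, and so $\sigma(6B)\leq\eps r$. Select discs $B_j$ by Lemma~\ref{lem:union}, and let $n_j$ be the corresponding times. By \eqref{eq:disc} and Lemma~\ref{lem:union}~(i), the resulting return map has the required type.
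\end{proof}

The point of Lemma~\ref{lem:return} is that, for large $M$, the lower bound for the capacity of the preimage does not depend on $a$. This allows us to iterate.

\begin{proposition}\label{prop:criterion}
Suppose that there are a disc $D$ and $\beta>0$ such that, for every $M\in\N$, the set $D\cap J$ contains $M$ pairwise disjoint compact sets $Z_i$ with $\kappa_D(Z_i)>\beta$. Then $\dimhyp f>1$.
\end{proposition}

In the proof we use the following result, which combines Katok's theorem in its holomorphic form \cite[Theorem~11.6.1]{PU10} with Bowen's formula \cite[Corollary~9.1.7]{PU10}. Here $h_\mu$ is the entropy of $\mu$, and $\chi_\mu\defeq\int\log|T'|\,d\mu$.

\begin{lemma}\label{lem:katok}
Let $T$ be holomorphic and without critical points on an open set $V\subseteq\C$. Suppose that $\mu$ is an ergodic $T$-invariant probability measure on a compact invariant subset of $V$, with $h_\mu>\chi_\mu>0$. Then $V$ contains a hyperbolic set for $T$ of Hausdorff dimension greater than one.
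\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Let $s$ be the radius of $D$, and note that $\beta<s$. Put $\alpha\defeq c_1\beta/(2A)$ and $a\defeq\alpha/s$, and fix $M\geq1/\eps(a)$. Take $2M$ sets $Z_i$ as in the hypothesis, and apply Lemma~\ref{lem:return} to each half of this family. We obtain return maps $T_0$ and $T_1$ of type $(D,\alpha,2A\alpha)$, whose domains are disjoint and lie in $D$. Together they form a return map $T$.

The map $T$ has finitely many critical points. Let $O$ be a union of small open discs around them, with $\gamma(O)\leq\alpha$. For $i\in\{0,1\}$, let $K_i$ be the set of points of $J\setminus O$ in the domain of $T_i$. By Lemma~\ref{lem:tolsa}~(i), if $X\subseteq D\cap J$ is compact and $\gamma(X)\geq\alpha$, then $K_i\cap T^{-1}(X)$ is again a compact subset of $D\cap J$ of capacity at least $\alpha$. We apply this repeatedly, starting from $X=Z_1$, and then use Lemma~\ref{lem:classical}~(iii). It follows that, for every sequence $e=(e_k)_{k\geq0}$ of zeros and ones, the compact set
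\[
\Lambda_e\defeq\{z : T^k(z)\in K_{e_k}\text{ for all }k\geq0\}
\]
satisfies $\gamma(\Lambda_e)\geq\alpha$. The union $\Lambda$ of these sets is compact, $T(\Lambda)\subseteq\Lambda$, and $T$ extends to a neighbourhood of $\Lambda$, locally as an iterate of $f$, without critical points.

We claim that the topological pressure of $T|_\Lambda$ for the potential $-\log|T'|$ is positive. Choose $\delta>0$, smaller than the distance between any two of the discs on which $T$ is defined, such that
\[
|T(x)-T(y)|\geq\tfrac23|T'(x)||x-y|,\quad\text{for }x,y\in\Lambda\text{ with }|x-y|\leq\delta.
\]
Let $F_k$ be a maximal $(k+1,\delta)$-separated subset of $\Lambda$. For each $y\in\Lambda$, there is $x\in F_k$ with $|T^j(x)-T^j(y)|\leq\delta$ for $0\leq j\leq k$. Then $x$ and $y$ have the same symbols $e_0,\ldots,e_{k-1}$, and
\[
|x-y|\leq r(x)\defeq\delta(3/2)^k|(T^k)'(x)|^{-1}.
\]
Hence, for each of the $2^k$ choices of these symbols, the discs $\cD(x,r(x))$ around the corresponding points $x\in F_k$ cover one of the sets $\Lambda_e$. By Lemma~\ref{lem:classical}~(i), their radii add up to at least $\alpha$. Therefore
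\[
\sum_{x\in F_k}|(T^k)'(x)|^{-1}\geq\frac\alpha\delta\Bigl(\frac43\Bigr)^k,
\]
which proves the claim.

By the variational principle, there is an ergodic probability measure $\mu$ on $\Lambda$ with $h_\mu>\chi_\mu$. Suppose that $\chi_\mu<0$. Then $|(T^k)'(x)|$ tends to zero exponentially for some $x\in\Lambda$. Since $\log|T'|$ is uniformly continuous near $\Lambda$, all the maps $T^k$ are defined and uniformly bounded on a small disc around $x$. This contradicts Lemma~\ref{lem:julia}, because $x\in J$. Thus $h_\mu>\chi_\mu\geq0$, and Ruelle's inequality $h_\mu\leq2\max\{\chi_\mu,0\}$ (see \cite[Section~11.1]{PU10}) shows that $\chi_\mu>0$.

Lemma~\ref{lem:katok} now gives a hyperbolic set $\Lambda'$ for $T$ with $\dimH\Lambda'>1$. Since $T$ has only finitely many times, the forward orbit of $\Lambda'$ under $f$ is a hyperbolic set for $f$.
\end{proof}

\section{Sets of positive recurrent capacity}\label{sec:recurrent}

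Our aim in this section is to show that, in Proposition~\ref{prop:criterion}, one set is enough.

\begin{theorem}\label{thm:key}
Let $f$ be a transcendental self-map of $S$. If $\kappa_D(Z)>0$ for some disc $D$ and some compact set $Z\subseteq J(f)$, then $\dimhyp f>1$.
\end{theorem}

We need to know that the Julia set is nowhere flat. This is classical for entire functions, and we include a proof that covers both settings; similar arguments appear in \cite{Bak65,EvS11}. It relies on the following theorem of Edrei \cite{Edr55}: if an entire function takes each value in an unbounded set only on the real line, then it is a polynomial.

\begin{lemma}\label{lem:not-flat}
If an open set $V$ meets $J$, then $J\cap V$ is not contained in a smooth arc.
\end{lemma}
\begin{proof}
Suppose that it is. Choose a repelling periodic point $p\in V$, of period $q$ and multiplier $\lambda$. Let $\Psi:\C\to S$ be its Poincar\'e function, so that $\Psi(0)=p$, $\Psi'(0)=1$ and $\Psi(\lambda z)=f^q(\Psi(z))$. The function $\Psi$ is not a polynomial. This follows from the functional equation if $S=\C$, and from the fact that $\Psi$ omits $0$ if $S=\C^*$.

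The set $\Sigma\defeq\Psi^{-1}(J)$ satisfies $\lambda\Sigma=\Sigma$, and near $0$ it lies in a smooth arc. If $u,v\in\Sigma\setminus\{0\}$, then $\lambda^{-k}u$ and $\lambda^{-k}v$ tend to $0$ along this arc, and so $u/v\in\R$. Thus $\Sigma$ lies in a line. Since $J$ is unbounded, this contradicts Edrei's theorem.
\end{proof}

\begin{lemma}\label{lem:everywhere}
Suppose that $X\subseteq D\cap J$ is a compact set with $\kappa_D(X)>0$, and that $V$ is an open set that meets $J$. Then there are a closed disc $B\subseteq V$ and $m\in\N$ such that $\kappa_D(B\cap f^{-m}(X))>0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:julia}, some point $z\in V\cap J$ is eventually mapped to a periodic point in $D$, and so visits $D$ infinitely often. Apply Lemma~\ref{lem:disc} with $Z=\{z\}$, with $\eta$ small and with $as<\kappa_D(X)$, and then use Lemma~\ref{lem:transport}.
\end{proof}

Let $\Omega$ be the set of points of $J$ whose orbits are dense in $J$. This is a Borel set. Since $J$ is perfect, $\Omega$ is completely invariant, and its points visit each open set that meets $J$ infinitely often. Hence
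\begin{equation}\label{eq:kappa-gamma}
\kappa_D(X)=\gamma(X),\quad\text{if }X\subseteq\Omega\text{ is compact and }D\cap J\neq\emptyset.
\end{equation}

For the rest of this section we assume that Theorem~\ref{thm:key} fails. That is, we assume that $\kappa_D(Z)>0$ for some $D$ and $Z$, but $\dimhyp f\leq1$. By \eqref{eq:kappa-gamma} and Proposition~\ref{prop:criterion}, the following then holds.
\begin{itemize}
\item[$(*)$] For each bounded set $K\subseteq\C$ and each $\beta>0$, there is $M\in\N$ such that $K\cap\Omega$ does not contain $M$ pairwise disjoint compact sets of capacity at least $\beta$.
\end{itemize}

\begin{lemma}\label{lem:dense}
We have $\gamma(\Omega\cap V)>0$ for every open set $V$ that meets $J$.
\end{lemma}
\begin{proof}
By \eqref{eq:kappa-gamma} and Lemma~\ref{lem:everywhere}, it is enough to show that $\gamma(\Omega)>0$. Let $V_1,V_2,\ldots$ be open discs that meet $J$ and induce a basis of its topology. Then $Z\setminus\Omega$ is the union of the compact sets
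\[
Z_k\defeq\{z\in Z : f^n(z)\notin V_k\text{ for all }n\geq0\}.
\]

We claim that $\kappa_D(Z_k)=0$ for all $k$. Suppose that $\kappa_D(Z_k)>0$, and let $D'$ be a disc containing $D\cup Z\cup V_k$. By Lemma~\ref{lem:everywhere}, there are a compact set $X\subseteq V_k\cap J$ and $m\in\N$ such that $f^m(X)\subseteq Z_k$ and $\kappa_{D'}(X)>0$. By the definition of $Z_k$,
\begin{equation}\label{eq:wander}
f^n(X)\cap X=\emptyset,\quad\text{for }n\geq m.
\end{equation}
Fix $\alpha$ with $0<\alpha<\kappa_{D'}(X)$, and apply Lemma~\ref{lem:return} repeatedly to the single set $Z_k$. We obtain $\beta>0$ and return maps $T_1,T_2,\ldots$, all of type $(D',\alpha,\beta)$ and with domains in $D'$, such that each time of $T_{i+1}$ exceeds each time of $T_i$ by at least $m$. The sets $T_i^{-1}(X)$ are pairwise disjoint, by \eqref{eq:wander}, and $\kappa_{D'}(T_i^{-1}(X))\geq\beta$, by Lemma~\ref{lem:transport}. Proposition~\ref{prop:criterion} now gives $\dimhyp f>1$, contrary to our assumption. This proves the claim.

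Now suppose that $\gamma(\Omega)=0$, and let $\eta>0$. For $k\geq1$, choose a neighbourhood $W_k$ of $Z_k$ and $N_k\in\N$ with $\gamma(W_k\cap R_{N_k}(D))\leq2^{-k}\eta$. The compact set $Z\setminus\bigcup_{k\geq1}W_k$ lies in $\Omega$, so it has a neighbourhood $W_0$ with $\gamma(W_0)\leq\eta$. Finitely many of the sets $W_0,W_1,\ldots$ cover $Z$, and hence $\kappa_D(Z)\leq2A\eta$, by Lemma~\ref{lem:tolsa}~(i). For small $\eta$, this is a contradiction.
\end{proof}

\begin{lemma}\label{lem:arc}
There are a smooth arc $\Gamma$ and a compact set $Y\subseteq\Gamma\cap\Omega$ such that $\gamma(Y)>0$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:dense} and \ref{lem:tolsa}~(iii), there is a non-zero dominated measure $\sigma$ on a compact subset of $\Omega$. Consider its upper density
\[
\Theta(z)\defeq\limsup_{r\to0}\frac{\sigma(\cD(z,r))}r.
\]

Suppose first that $\Theta=0$ on a compact set $Y'\subseteq\Omega$ with $\sigma(Y')>0$. Fix a disc $D'$, of radius $s$, that meets $J$, and let $M\in\N$. By Lemma~\ref{lem:dense}, there are $a\in(0,1]$ and pairwise disjoint compact sets $X_1,\ldots,X_M\subseteq\Omega\cap D'$ with $\gamma(X_i)\geq as$. By Lemma~\ref{lem:disc}, each point of $Y'$ is the centre of a closed disc $B$, of radius $r<1$, such that for some $n$ and for all $i$,
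\[
\gamma(B\cap f^{-n}(X_i))\geq\eps(a)r\geq\sigma(6B).
\]
For the last inequality we have used that $r$ can be taken arbitrarily small. Select discs $B_j$ by Lemma~\ref{lem:union}, and let $T$ be the corresponding return map. Then $T^{-1}(X_1),\ldots,T^{-1}(X_M)$ are pairwise disjoint compact subsets of $\Omega$, lying within distance one of $Y'$, and each has capacity at least $c_0\sigma(Y')$. Since $M$ is arbitrary, this contradicts $(*)$.

Hence $\Theta>0$ almost everywhere with respect to $\sigma$, and so there is a compact set $Y'\subseteq\Omega$ with $\sigma(Y')>0$ on which $\Theta$ is bounded away from zero. Then $Y'$ has finite length \cite[Theorem~6.9]{Mat95}, and $\gamma(Y')\geq\sigma(Y')>0$. By Lemma~\ref{lem:david}, there is a smooth arc $\Gamma$ such that $Y\defeq Y'\cap\Gamma$ has positive length and, by the same lemma, positive capacity.
\end{proof}

To finish the proof, we rescale the iterates near the points of $Y$. If the rescaled maps degenerate, then they pull back many disjoint sets at the same scale. If they do not, then they pull back parts of $\Omega$ to sets that miss $\Gamma$. Both possibilities contradict $(*)$.

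\begin{proof}[Proof of Theorem~\ref{thm:key}]
Let $\Gamma$ and $Y$ be as in Lemma~\ref{lem:arc}. Let $p$ be a repelling periodic point of period $q$, let $\phi$ be the local inverse of $f^q$ that fixes $p$, and put $\lambda\defeq\phi'(p)$. By Koebe's distortion theorem, there is $r>0$ such that $\cD(p,2r)\subseteq S$ and $|(\phi^k)'/\lambda^k-1|\leq1/2$ on this disc, for all $k$. By Lemma~\ref{lem:dense}, there is a compact set $X\subseteq\Omega\cap D(p,r)$ with $\gamma(X)>0$; note that $p\notin X$. Apply Lemma~\ref{lem:classical}~(iv) to a sufficiently sparse subsequence of the sets $\phi^k(X)$. We obtain $a\in(0,1]$, nested discs $D_i\defeq D(p,s_i)$ with $2r\geq s_1>s_2>\cdots$, and pairwise disjoint compact sets
\[
X_i\subseteq\Omega\cap D_i\quad\text{with}\quad\gamma(X_i)\geq as_i,\quad\text{for }i\geq1.
\]
Let $L$, $\rho$ and $\eps$ correspond to this value of $a$, which is independent of $i$.

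Fix $M\in\N$. If $n$ is sufficiently large, $z\in Y$ and $f^n(z)\in D_M$, then Lemma~\ref{lem:disc} applies to each of $D_1,\ldots,D_M$. We denote the radii defined by \eqref{eq:d} by
\[
d_1(z,n)>d_2(z,n)>\cdots>d_M(z,n).
\]
They depend continuously on $z$, and tend to zero as $n\to\infty$. Let $Y_M$ be the Borel set of those $z\in Y$ for which there are infinitely many $n$ with
\begin{equation}\label{eq:degenerate}
f^n(z)\in D_M\quad\text{and}\quad d_M(z,n)\geq\tfrac12d_1(z,n).
\end{equation}

\smallskip\noindent
\emph{Case 1: $\gamma(Y\setminus Y_M)=0$ for all $M$.} Let $M\in\N$. By Lemma~\ref{lem:tolsa}~(i), there is a compact set $Y'\subseteq Y_M$ with $\gamma(Y')\geq\gamma(Y)/(2A)$. For each $z\in Y'$, choose $n$ satisfying \eqref{eq:degenerate} and so large that $B\defeq\cD(z,\rho d_1(z,n))$ has radius less than one. By \eqref{eq:disc},
\[
\gamma(B\cap f^{-n}(X_i))\geq\eps\rho d_i(z,n)\geq\frac\eps2\,\rho d_1(z,n),\quad\text{for }1\leq i\leq M.
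\]
Select discs by Lemma~\ref{lem:union}, and let $T$ be the corresponding return map. The sets $T^{-1}(X_1),\ldots,T^{-1}(X_M)$ are pairwise disjoint compact subsets of $\Omega$, lying within distance one of $Y$. By Lemma~\ref{lem:union}~(ii), each has capacity at least $c_1\eps\gamma(Y)/(4A)$. This bound is independent of $M$, which contradicts $(*)$.

\smallskip\noindent
\emph{Case 2: $\gamma(Y\setminus Y_M)>0$ for some $M$.} Choose a compact set $Y'\subseteq Y\setminus Y_M$ with $\gamma(Y')>0$. Let $\mathcal G$ be the family of holomorphic maps $g:\D\to\cD(p,Ls_1)$ such that
\[
g(0)\in J\cap\overline{D_M}\quad\text{and}\quad\max_{|\zeta|\leq1/2}|g(\zeta)-p|\geq Ls_M.
\]
This family is compact and, since $L>1$, it contains no constants. We claim that there is $\delta\in(0,1)$ such that
\begin{equation}\label{eq:off-line}
\gamma\bigl(\{\zeta\in\D : |\operatorname{Im}\zeta|>\delta\text{ and }g(\zeta)\in\Omega\}\bigr)>\delta,\quad\text{for all }g\in\mathcal G.
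\end{equation}

By compactness, it suffices to prove this for all $g$ close to a given $g_0\in\mathcal G$. The set $g_0^{-1}(J)$ is non-empty and has no isolated points, so it contains points that are not critical for $g_0$. These cannot all be real, by Lemma~\ref{lem:not-flat}. So there is $\zeta_0\in\D\setminus\R$ such that $g_0'(\zeta_0)\neq0$ and $w_0\defeq g_0(\zeta_0)\in J$. Choose a small $r_0>0$. Then every $g$ sufficiently close to $g_0$ has an inverse branch $\psi$, defined near $\cD(w_0,2r_0)$, with
\[
|g_0'(\zeta_0)\psi'-1|\leq\tfrac12\quad\text{and}\quad|\operatorname{Im}\psi|>\tfrac12|\operatorname{Im}\zeta_0|.
\]
Since $\gamma(\Omega\cap D(w_0,r_0))>0$ by Lemma~\ref{lem:dense}, the claim follows from Lemma~\ref{lem:classical}~(iv).

Now let $z\in Y'$, and let $\tau$ be a unit tangent vector to $\Gamma$ at $z$. Since $z\in\Omega\setminus Y_M$, there are arbitrarily large $n$ with $f^n(z)\in D_M$ and $d_M(z,n)<d/2$, where $d\defeq d_1(z,n)$. For these $n$, the map $\zeta\mapsto f^n(z+\tau d\zeta)$ belongs to $\mathcal G$. When $d$ is small, $\Gamma\cap D(z,d)$ lies within distance $\delta d$ of the tangent line at $z$. By \eqref{eq:off-line} and the complete invariance of $\Omega$, the disc $\cD(z,d)$ then contains a compact subset of $\Omega\setminus\Gamma$ of capacity at least $\delta d$.

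As $d$ can be taken arbitrarily small, Lemma~\ref{lem:union}~(ii) shows that every neighbourhood of $Y'$ contains a compact subset of $\Omega\setminus\Gamma$ of capacity at least $c_1\delta\gamma(Y')$. Each such set is at a positive distance from $Y'$. Hence, by passing to smaller and smaller neighbourhoods, we find infinitely many of these sets that are pairwise disjoint. This contradicts $(*)$ again, and the theorem is proved.
\end{proof}

\section{The escaping set of an entire function}\label{sec:plane}

In this section $f$ is a transcendental entire function. We start by showing that a non-escaping Fatou component gives rise to recurrent capacity in the Julia set.

\begin{lemma}\label{lem:fatou}
If $F(f)\not\subseteq I(f)$, then $\kappa_D(Z)>0$ for some disc $D$ and some compact set $Z\subseteq J(f)$.
\end{lemma}
\begin{proof}
There are a Fatou component $U$ and a sequence $n_k\to\infty$ such that $f^{n_k}$ converges in $U$ to a finite limit function $\varphi$. Non-constant limit functions only occur in components that are eventually mapped into a Siegel disc (see \cite[Section~4]{Ber93}). After replacing $U$ by this Siegel disc if necessary, we can therefore assume that $\varphi$ is either constant or the identity. By the maximum principle and Lemma~\ref{lem:julia}, no Jordan curve in $U$ surrounds a point of $J(f)$. So $U$ is simply connected.

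For $1/2\leq t<1$, let $C_t\subseteq U$ be the image of the circle of radius $t$ under a fixed Riemann map $\D\to U$. There is $\delta>0$ such that $\diam C_t\geq3\delta$ for all $t$. Choose $z_0\in\partial U$, put $Z\defeq J(f)\cap\cD(z_0,\delta)$, and let $D$ be a disc containing $\varphi(\cD(z_0,\delta))$.

Let $W$ be a neighbourhood of $Z$. As $t\to1$, the curves $C_t$ come arbitrarily close to $z_0$, and leave every compact subset of $U$. So, for $t$ close to $1$, the curve $C_t$ has a subarc in $W\cap\cD(z_0,\delta)$ of diameter at least $\delta/2$. This arc is mapped into $D$ by $f^{n_k}$ for all large $k$. By Lemma~\ref{lem:classical}~(ii), it follows that $\kappa_D(Z)\geq\delta/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Hyperbolic sets do not meet $I(f)$, so (a) implies (b). Since $I(f)$ is a Borel set, (b) implies (c) by Lemma~\ref{lem:classical}~(ii). Writing $D_k\defeq D(0,k)$, we have
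\[
\C\setminus I(f)=\bigcup_{k\geq1}\ \bigcap_{N\geq1}\bigl(D_k\cap R_N(D_k)\bigr),
\]
and so (c) implies (d) by Lemma~\ref{lem:tolsa}~(i).

Suppose that (d) holds for the disc $D$. If $F(f)\not\subseteq I(f)$, then (a) follows from Lemma~\ref{lem:fatou} and Theorem~\ref{thm:key}. Otherwise, put $Z\defeq J(f)\cap\overline D$, and let $W$ be a neighbourhood of $Z$. Then $f^n\to\infty$ uniformly on the compact set $\overline D\setminus W\subseteq F(f)$, and hence $D\cap R_N(D)\subseteq W$ for all large $N$. So $\kappa_D(Z)$ is at least the limit in (d), and (a) follows again from Theorem~\ref{thm:key}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:connectivity}]
Let $\eta>0$ and $D_k\defeq D(0,k)$. Since condition (d) of Theorem~\ref{thm:main} fails, for each $k\geq1$ there is $N_k$ such that the open set $O_k\defeq D_k\cap R_{N_k}(D_k)$ has capacity at most $2^{-k}\eta/A$. Put $O\defeq\bigcup_kO_k$, so that $\gamma(O)\leq\eta$. If $z\in D_k\setminus O$, then $|f^n(z)|\geq k$ for $n\geq N_k$. This proves (i).

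By Lemma~\ref{lem:classical}~(ii), each component of $O$ has diameter at most $4\eta$. The boundaries of these components lie in $\C\setminus O\subseteq I(f)$, and this proves (ii).

In particular, $\C\setminus I(f)$ contains no continuum. If $I(f)\cap V$ were disconnected for some domain $V$, then $V$ would be separated by a relatively closed subset of $V$ that does not meet $I(f)$. This is impossible, since a relatively closed set that separates a plane domain contains a continuum.

Finally, take $\eta=1$, and let $G_n$ be the union of $D(0,5n)$ and all the components of $O$ that meet this disc. Then $G_n$ is a domain, $G_n\subseteq D(0,5n+5)$, and $\partial G_n\cap O=\emptyset$. By adding to $G_n$ its bounded complementary components, we obtain an increasing sequence of bounded simply connected domains that exhaust $\C$ and have their boundaries in $I(f)$. Since $I(f)$ is connected, it is a spider's web.
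\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:list}]
Case (i) follows from Theorem~\ref{thm:connectivity}. In case (iv), condition (c) of Theorem~\ref{thm:main} holds, by Lemmas~\ref{lem:classical}~(ii) and~\ref{lem:david}. A Fatou component that is not contained in $I(f)$ is disjoint from $I(f)$, so (ii) is a special case of (iv). An attracting or parabolic cycle gives such a component. By a theorem of P\'erez-Marco \cite{PM97}, an irrationally indifferent periodic point lies in a continuum that is invariant under an iterate of $f$. Thus (iii) also reduces to (iv).

In case (v), we can choose $R>0$ so large that $\{z:|f(z)|<R\}$ has an unbounded component $V$ that contains a periodic cycle. Let $p$ be a point of this cycle, and let $V_n$ be the component of $f^{-n}(V)$ containing $p$. If $V_n$ were bounded, then $f^n:V_n\to V$ would be proper, and hence surjective, and so $V$ would be bounded. Therefore $V_n$ contains an arc in $\cD(p,1)$ of diameter at least one. Since $f^{n+1}$ maps this arc into $D(0,R)$, condition (d) of Theorem~\ref{thm:main} holds for any disc containing $\cD(p,1)\cup D(0,R)$.
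\end{proof}

\section{The punctured plane}\label{sec:punctured}

It remains to prove Theorem~\ref{thm:punctured}. In $\C^*$ the iterates have no zeros, and the minimum principle supplies the recurrent capacity.

\begin{proof}[Proof of Theorem~\ref{thm:punctured}]
The Julia set contains a continuum $Z$. Indeed, otherwise the compact set $J(f)\cup\{0,\infty\}$ would be totally disconnected, and $F(f)$ would be a domain of infinite connectivity. But Baker \cite{Bak87} proved that each Fatou component of $f$ has connectivity at most two.

Let $W\subseteq\C^*$ be a neighbourhood of $Z$, and let $N\in\N$. For $z\in Z$, choose a disc $B=\cD(z,r)\subseteq W$. By Lemma~\ref{lem:julia}, there are $n\geq N$ and $z'\in D(z,r/2)$ with $|f^n(z')|<1$. By the maximum principle for $1/f^n$, there is a continuum in $B$, joining $z'$ to $\partial B$, on which $|f^n|\leq|f^n(z')|$. This continuum lies in $W\cap R_N(\D)$, and has capacity at least $r/8$. By Lemma~\ref{lem:union}~(ii),
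\[
\gamma(W\cap R_N(\D))\geq c_1\gamma(Z)/8.
\]
Hence $\kappa_\D(Z)>0$, and Theorem~\ref{thm:key} shows that $\dimhyp f>1$.
\end{proof}

\end{document}
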